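# Free Energy and Height Fluctuations of Dimers with Slowly Varying Weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+o(1)$, the partition function of lozenge and domino tilings of the torus whose edge weights are arbitrary smooth functions of the macroscopic position. We assume only that the limit shape is everywhere liquid. The constant term consists of a local integral, the Polyakov–Liouville action with central charge one, and the partition function of a compactified free field. The last two are taken in a curved geometry selected by the limit shape. We deduce that the height fluctuations are asymptotically a Gaussian free field plus an independent discrete Gaussian winding.

The proof adapts the tiling action and the patched parametrix that Huang introduced for uniform tilings of polygons. Conjugation by the action flattens the two surfaces on which the symbol of the Kasteleyn matrix vanishes. We construct second-order approximate resolvents near and away from these surfaces, patch them together, and remove the error by a Neumann series.

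# Part I. Results and Preliminaries

## 1. Introduction

The dimer model gives each perfect matching of a graph the product of its edge weights. On a planar bipartite graph, a matching is equivalent to a discrete height function and the partition function is a determinant. Predictions of two-dimensional field theory for random surfaces can therefore be tested on it exactly.

The first level of description is the variational principle of Cohn, Kenyon and Propp [CKP]. On a graph with $n^2$ cells, it identifies the limit shape and gives $\log Z_n$ with an error $o(n^2)$.

The second level is a prediction. The limit shape defines a conformal structure [KO], and the model should behave like a free field on the resulting surface, or equivalently like a Dirac fermion in curved space [ADSV]. This predicts the fluctuations of the height. It also predicts the constant term of $\log Z_n$, which should come from a regularized determinant of the Dirac operator, up to local terms.

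In this paper we prove both predictions on the torus, for smoothly varying weights with a liquid limit shape. Such weights have neither translation symmetry nor an integrable structure. They include the tilts of the uniform measure in the large deviation regime, so our result sharpens the variational principle from $o(n^2)$ to $o(1)$. To our knowledge, neither prediction was known for this class of weights. See [CD] for a recent discussion of the Gaussian prediction for general weights.

### 1.1. Approaches to finite-size corrections

*Fourier diagonalization.* For periodic weights, the Kasteleyn determinant is an explicit product. Its constant term was computed by Ferdinand [Fe] for dominoes, by Boutillier and de Tilière [BT] for lozenges, and by Kenyon, Sun and Wilson [KSW] for general periodic graphs. The papers [BT, KSW] also obtain a discrete Gaussian law for the winding. The limit shape is flat in all these cases.

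*Perturbations of flat weights.* Dubédat [Du] perturbed isoradial weights by $O(1/n)$ and related the ratio of determinants to families of Cauchy–Riemann operators. This gives the compactified free field on flat tori; see also [DG]. Our weights vary by order one.

*Discrete Laplacians.* The constant term in the determinant of a discrete Laplacian on a flat surface is a regularized determinant [Ke1, CJK, Fi, IK]. We borrow from this literature the separation of a determinant into a lattice part and a continuum part.

*Integrable weights and domains.* Loop equations give Gaussian fluctuations for special non-uniform weights [GH] and for glued trapezoids [BGG]. They require exact formulas for the law of a section or for the transition probabilities.

*Parametrices.* Kenyon [Ke2] used exponential approximate solutions, built from the complex Burgers equation, to treat curved limit shapes with specially chosen boundaries. Huang [Hu] proved Gaussian fluctuations for uniform lozenge tilings of polygons. He constructs local approximate inverses from a tiling action, patches them with a partition of unity, and sums a Neumann series.

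*Our approach.* We carry Huang's scheme over to variable weights and use it to compute the determinant itself. His local pieces are contour integrals, which rely on constant weights. Ours are symbol expansions, patched in phase space and carried two orders beyond the leading term.

## 2. Main Results

### 2.1. Dimer models on the torus

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$, $n\ge 3$, $h=1/n$ and $\mathbb T_n=h\mathbb Z^2/\mathbb Z^2$. Let $\mathcal K$ be either $\{(0,0),(1,0),(0,1)\}$ or this set together with $(1,1)$. Place a white and a black vertex at each point of $\mathbb T_n$. Join the white vertex at $x$ to the black vertex at $x+hk$ for each $k\in\mathcal K$. The first choice gives the honeycomb lattice (lozenges) and the second gives the square lattice (dominoes).

A dimer configuration is a map $\mathbf k:\mathbb T_n\to\mathcal K$ for which $x\mapsto x+h\mathbf k(x)$ is a permutation. Its nonzero steps, drawn as segments, form disjoint simple oriented loops. These are the level lines of the multivalued height function $H_n$.

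For a smooth real one-form $\omega$, let $X_n(\omega)$ be its integral over the loops. With the appropriate orientation, $X_n(\omega)=\int dH_n\wedge\omega$. The *winding* is the total homology class $\mathbf m=h\sum_x\mathbf k(x)\in\mathbb Z^2$.

A *weight function* is a family $\lambda=(\lambda_k)_{k\in\mathcal K}$ of smooth real functions on $\mathbb T$. Write
$$[f]_k(x)=\int_0^1f(x+rhk)\,dr,$$
and give the edge from $x$ to $x+hk$ the weight $\exp[\lambda_k]_k(x)$. Let $Z_n(\lambda)$ be the partition function.

We identify one-forms with vector-valued functions and write $\lambda+\omega$ for the weight function $(\lambda_k+k\cdot\omega)_k$. Then
$$\text{replacing $\lambda$ by $\lambda+\omega$ multiplies the weight of each configuration by }e^{nX_n(\omega)}.\tag{2.1}$$

### 2.2. Limit shapes and liquid weights

Set $\varsigma_{(0,0)}=1$, and $\varsigma_k=-1$ for the other steps. The local characteristic polynomial and its Ronkin function are
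$$P(x,z)=\sum_{k\in\mathcal K}\varsigma_ke^{\lambda_k(x)}z^k,\qquad R(x,\mu)=\int_{[0,2\pi]^2}\log|P(x,e^{\mu+i\xi})|\,\frac{d\xi}{(2\pi)^2}.$$
The function $R$ is convex in $\mu\in\mathbb R^2$. Let $\mathfrak A_x$ be the set of $\mu$ for which each of the numbers $e^{\lambda_k(x)+k\cdot\mu}$ is smaller than the sum of the others. This is the liquid phase of the weights frozen at $x$ [KOS].

**Definition 2.1.** A weight function is *liquid* if there is $\psi\in C^\infty(\mathbb T)$ such that $\nabla\psi(x)\in\mathfrak A_x$ for all $x$ and the field $\rho(x)=\nabla_\mu R(x,\nabla\psi(x))$ is divergence free. We then put
$$\mathcal F(\lambda)=\int_{\mathbb T}R(x,\nabla\psi)\,dx,\qquad \bar\rho(\lambda)=\int_{\mathbb T}\rho\,dx .$$

By convexity, $\psi$ minimizes the integral defining $\mathcal F$. This minimization is the Legendre dual of the entropy maximization in [CKP], and $\rho$ is the rotated gradient of the limit shape.

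**Remark 2.2.** Liquid weights form an open set containing $\lambda=0$ (Proposition 4.2), and they need not be close to constants. On the honeycomb lattice, take any smooth divergence-free $\rho$ with $\rho_1,\rho_2>0$ and $\rho_1+\rho_2<1$. The weights $\sin\pi(\rho_1+\rho_2)$, $\sin\pi\rho_1$, $\sin\pi\rho_2$ are then liquid, with $\psi=0$ and this field $\rho$. Thus every smooth non-frozen shape occurs.

### 2.3. The conformal structure

By Lemma 4.1, there is a unique $\theta(x)\in(0,\pi)\times(-\pi,0)$ with $P(x,e^{\nabla\psi+i\theta})=0$. Moreover, the complex vector field
$$V=\sum_k k\,\varsigma_k\,e^{\lambda_k+k\cdot(\nabla\psi+i\theta)}$$
satisfies $\operatorname{Im}(V_1\overline{V_2})>0$. It defines a conformal structure on $\mathbb T$, whose Dirichlet norm on real one-forms is
$$\|\omega\|^2=\int_{\mathbb T}\frac{|V\cdot\omega|^2}{\operatorname{Im}(V_1\overline{V_2})}\,dx .$$

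By uniformization, there is a diffeomorphism $\Phi$ of $\mathbb T$, homotopic to the identity, such that
$$\Phi_*V=v\,(\tau\partial_1+\partial_2).\tag{2.2}$$
Here $\operatorname{Im}\tau>0$ and $v$ is a nowhere vanishing smooth function. The *Liouville action* of the metric in which $\operatorname{Re}V$ and $\operatorname{Im}V$ are orthonormal is
$$\mathcal W(\lambda)=\frac1{24\pi}\big\|d\log|v|\big\|^2 .$$

Let $\mathsf g$ be the symmetric matrix with $s\cdot\mathsf gs=|\tau s_1+s_2|^2/\operatorname{Im}\tau$. With $\eta$ the Dedekind function, define
$$Q(y)=\frac\pi2\,y\cdot\mathsf g^{-1}y=\frac{\pi|y_1-\tau y_2|^2}{2\operatorname{Im}\tau},\qquad 
\Xi_\tau(y)=\frac{1}{\sqrt{2\operatorname{Im}\tau}\,|\eta(\tau)|^2}\sum_{m\in\mathbb Z^2}e^{-Q(m-y)} .$$

Every one-form is an orthogonal sum of an exact part, a harmonic part $\omega^{\rm h}$ and a coexact part $\omega^{\rm co}$. Let $s(\omega)\in\mathbb R^2$ be the periods of $\omega^{\rm h}$. Harmonic forms are constant in the coordinates (2.2), so $\|\omega^{\rm h}\|^2=s(\omega)\cdot\mathsf g\,s(\omega)$.

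### 2.4. Main results

**Assumption 2.3.** The weight functions $\lambda^{(n)}$ converge in $C^\infty$ to a liquid weight function $\lambda$.

Then $\lambda^{(n)}$ is liquid for large $n$, and we write $\mathcal F_n,\rho_n,\bar\rho_n$ for its data. The objects $\tau$, $Q$, $\mathcal W$ and $\|\cdot\|$ refer to $\lambda$. The constant sequence is the main case of interest.

**Theorem 2.4.** *Under Assumption 2.3,*
$$Z_n(\lambda^{(n)})=(1+o(1))\,\exp\big(n^2\mathcal F_n+\mathcal W(\lambda)+\mathcal L(\lambda)\big)\,\Xi_\tau(n\bar\rho_n).$$
*Here $\mathcal L(\lambda)$, given by (8.4), is the integral over $\mathbb T$ of a function of $\lambda+d\psi$ and its derivatives of order at most two.*

For constant weights $\mathcal W=\mathcal L=0$, and the formula reduces to those of [BT, KSW].

**Theorem 2.5.** *Under Assumption 2.3, let $\omega$ be a smooth real one-form and $s=s(\omega)$. Then the dimer measure with weights $\lambda^{(n)}$ satisfies*
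$$\mathbb E\exp\Big(X_n(\omega)-n\int_{\mathbb T}\rho_n\cdot\omega\,dx\Big)
=e^{\|\omega^{\rm co}\|^2/(2\pi)}\,\frac{\sum_{m}e^{s\cdot(m-n\bar\rho_n)-Q(m-n\bar\rho_n)}}{\sum_{m}e^{-Q(m-n\bar\rho_n)}}+o(1).$$

Take a subsequence along which $n\bar\rho_n$ converges modulo $\mathbb Z^2$. Theorem 2.5 gives convergence in law, jointly over test forms, of the height function centered at $n$ times its limit shape. The limit is the sum of two independent fields:

- $\pi^{-1/2}$ times the Gaussian free field of the conformal structure $V$;
- a multivalued harmonic function whose periods have a discrete Gaussian law.

**Remark 2.6.** Other discretizations are covered. To give the edge from $x$ the weight $e^{\lambda_k(x)}$, take
$$\lambda_k^{(n)}=\lambda_k-\tfrac h2(k\cdot\nabla)\lambda_k+\tfrac{h^2}{12}(k\cdot\nabla)^2\lambda_k .$$
Then $[\lambda^{(n)}_k]_k=\lambda_k+O(h^3)$, so the two weights of any configuration agree up to a factor $1+O(h)$.

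We make no claim about limit shapes with frozen facets, or about larger fundamental domains.

## 3. Proof Strategy

### 3.1. Kasteleyn theory

For $\beta\in\mathbb R^2$, let $\ell^2_\beta$ be the space of functions on $h\mathbb Z^2$ with *twist* $\beta$, meaning that $f(x+j)=e^{i\beta\cdot j}f(x)$ for $j\in\mathbb Z^2$. Its inner product is $(f,f')=h^2\sum_{x\in\mathbb T_n}f\overline{f'}$. Define $L^2_\beta$ on $\mathbb R^2$ in the same way. With $T^kf(x)=f(x+hk)$, the Kasteleyn operator is
$$K=\sum_{k\in\mathcal K}\varsigma_k\,e^{[\lambda_k]_k}\,T^k .$$
For $\alpha\in\{0,\pi\}^2$, let $D_\alpha$ be its determinant on $\ell^2_\alpha$. Put $E_{(0,0)}=-D_{(0,0)}$, and $E_\alpha=D_\alpha$ for the other three twists. The following is a form of Kasteleyn's formula.

**Proposition 3.1.** *The $E_\alpha$ are real, $Z_n=\frac12\sum_\alpha E_\alpha$, and $E_\alpha+E_{\alpha'}\ge0$ for $\alpha\neq\alpha'$.*

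*Proof.* Expand $D_\alpha$ over permutations. A loop with $l$ steps contributes the sign $(-1)^{l-1}(-1)^l=-1$.

The loops are simple and disjoint, and their homology classes are nonzero with nonnegative coordinates. They therefore share one primitive class, and their number is $\gcd(\mathbf m_1,\mathbf m_2)$. So a configuration enters with the factor $e^{i\alpha\cdot\mathbf m}$ if $\mathbf m\in2\mathbb Z^2$, and with $-e^{i\alpha\cdot\mathbf m}$ otherwise.

It follows that $E_\alpha=Z_n-2Z^\alpha$, where $Z^\alpha$ is the total weight of one class of $\mathbf m$ modulo $2$. Each class occurs for exactly one $\alpha$. The claims follow. ∎

### 3.2. Proof ideas and outline

*The action.* The divergence condition in Definition 2.1 says that $\theta=\nabla\vartheta$ for a function $\vartheta$ on $\mathbb R^2$. The action $S=\psi+i\vartheta$ then solves $P(x,e^{\nabla S})=0$. For constant weights, this is the equation satisfied by the critical value of the tiling action in [Hu]. After conjugation by $e^{n\psi}$, the symbol of $K$ vanishes exactly on the two surfaces $\xi=\pm\theta(x)$. Conjugation by $e^{\pm in\vartheta}$ moves either surface to $\xi=0$ (Sections 4 and 5).

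*Local parametrices and patching.* We approximate $(K^*K+t)^{-1}$ in three charts, one for each surface and one for their complement. The flattening makes the expansion parameter $h/\sqrt t$. The patched approximation therefore remains valid down to $t\asymp h^2$ (Sections 5 and 6).

*The determinant.* The eigenvalues of $K^*K$ of order $h^2$ are governed by a Dirac operator (Section 7). Matching the two ranges gives $|D_\alpha|$ (Section 8).

*Signs and fluctuations.* The inequalities of Proposition 3.1 determine the signs. Theorem 2.5 follows by applying Theorem 2.4 to $\lambda^{(n)}+h\omega$ (Section 9).

### 3.3. Related work

Melin and Sjöstrand [MS] found, for analytic non-self-adjoint operators in two dimensions, that a complex weight makes the zero set of the symbol a Lagrangian torus carrying a Cauchy–Riemann operator. Our charts express the same geometry on the lattice. The continuum computations in Section 7 are classical and go back to Ray and Singer [RS], Polyakov [Po], and Alvarez-Gaumé, Moore and Vafa [AMV]. A perturbation of the weights with a nontrivial microscopic period can lead to a different, massive limit [BMR].

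### 3.4. Notation

We write $\langle g\rangle$ for the average of $g(x,\xi)$ over $\mathbb T\times(\mathbb R/2\pi\mathbb Z)^2$, and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. We put $J(y_1,y_2)=(-y_2,y_1)$. Implicit constants are independent of $n$, $t$ and the twist, and are uniform along the sequence $\lambda^{(n)}$. We usually omit the superscript $(n)$.

# Part II. Action and Parametrix

## 4. Limit Shape and Action

The first lemma is standard [CKP, KOS]. We include its proof to fix the signs.

**Lemma 4.1.** *For $\mu\in\mathfrak A_x$, the function $\xi\mapsto P(x,e^{\mu+i\xi})$ has exactly two zeros $\pm\theta$, where $\theta\in(0,\pi)\times(-\pi,0)$ depends smoothly on $(\lambda(x),\mu)$. Define $V$ as in Section 2.3, with $\mu$ in place of $\nabla\psi$. Then $\kappa=V_1/V_2$ has positive imaginary part, and*
$$\nabla_\mu R=\frac{J\theta}{\pi},\qquad \omega\cdot(\nabla_\mu^2R)\,\omega=\frac{|\kappa\omega_1+\omega_2|^2}{\pi\operatorname{Im}\kappa}.\tag{4.1}$$

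**Proposition 4.2.** *Liquid weight functions form an open set in $C^\infty$. The function $\psi$, normalized to have mean zero, is unique and depends continuously on $\lambda$ in $C^\infty$. The quantities $\mathcal F$ and $\bar\rho$ are smooth in $\lambda$. Along the line $\lambda+r\omega$, at $r=0$,*
$$\partial_r\mathcal F=\int\rho\cdot\omega\,dx,\qquad \partial_r^2\mathcal F=\frac{\|\omega^{\rm h}\|^2+\|\omega^{\rm co}\|^2}{\pi},\qquad \partial_r\bar\rho=\frac{\mathsf g\,s(\omega)}{\pi}.\tag{4.2}$$

*Proof of Lemma 4.1.* Let $a,b,c,d$ be the numbers $e^{\lambda_k+k\cdot\mu}$ for $k=(0,0),(1,0),(0,1),(1,1)$, with $d=0$ on the honeycomb lattice. With $z_j=e^{i\xi_j}$, the function is $(a-bz_1)-(c+dz_1)z_2$.

The difference $|c+dz_1|^2-|a-bz_1|^2$ is affine in $\cos\xi_1$. Since $\mu\in\mathfrak A_x$, it is positive at $\xi_1=0$ and negative at $\xi_1=\pi$. It therefore vanishes at exactly two points $\pm\theta_1$, with $\theta_1\in(0,\pi)$. At $\xi_1=\theta_1$, the root $z_2=(a-bz_1)/(c+dz_1)$ has negative imaginary part, and
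$$\kappa=\frac{bz_1}{a-bz_1}+\frac{dz_1}{c+dz_1}$$
has positive imaginary part.

By Jensen's formula, $R$ is the average over $\xi_1$ of $\log\max(|a-bz_1|,|c+dz_1|)$. Hence $\partial_{\mu_2}R=\theta_1/\pi$, and by symmetry $\partial_{\mu_1}R=-\theta_2/\pi$.

Differentiating the equation for the zero gives $\kappa(d\mu_1+i\,d\theta_1)+d\mu_2+i\,d\theta_2=0$. Solving for $d\theta$ gives the Hessian. ∎

*Proof of Proposition 4.2.* Any two solutions $\psi$ are minimizers of the same convex functional. Since $R$ is strictly convex near $\nabla\psi(x)$, their gradients agree.

The map $(\lambda,\psi)\mapsto\operatorname{div}\nabla_\mu R(x,\nabla\psi)$ is smooth between Hölder spaces near a solution. Its derivative in $\psi$ is $\operatorname{div}(\nabla^2_\mu R\,\nabla\,\cdot\,)$, which is an isomorphism on functions of mean zero by Schauder theory. The implicit function theorem and elliptic regularity give the qualitative claims.

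The Ronkin function of $\lambda+r\omega$ is $R(x,\mu+r\omega(x))$. Since $\operatorname{div}\rho=0$, the first formula in (4.2) follows.

The field $\dot\rho=\nabla_\mu^2R\,(\omega+\nabla\dot\psi)$ is also divergence free. By (4.1), this says that $\omega+d\dot\psi$ is orthogonal to exact forms, so it equals $\omega^{\rm h}+\omega^{\rm co}$. Thus $\pi\int\dot\rho\cdot\omega'\,dx$ is the Dirichlet inner product of $\omega^{\rm h}+\omega^{\rm co}$ with $\omega'$. Take first $\omega'=\omega$, and then $\omega'$ constant. ∎

By (2.1), replacing $\lambda$ by $\lambda+d\psi$ changes no configuration weight. *We assume from now on that $\psi=0$.* Set $p(x,\xi)=P(x,e^{i\xi})$, so that $\mathcal F=\langle\log|p|\rangle$.

By (4.1) and $\operatorname{div}\rho=0$, the form $\theta$ is closed. Let $\vartheta$ be a primitive on $\mathbb R^2$. Its periods $\bar\theta$ satisfy $J\bar\theta=\pi\bar\rho$.

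## 5. Charts and Local Parametrices

### 5.1. Symbols

The space $\ell^2_\beta$ has the orthonormal basis $\mathsf e_\xi(x)=e^{i\xi\cdot x/h}$, where $\xi$ runs over a translate of the grid $2\pi h\mathbb Z^2/2\pi\mathbb Z^2$. For a periodic symbol $g$, define $\operatorname{Op}(g)\mathsf e_\xi=g(\cdot,\xi)\,\mathsf e_\xi$. Then
$$\operatorname{tr}\operatorname{Op}(g)=h^2\sum_{x,\xi}g,\qquad \|\operatorname{Op}(g)\|_2^2=h^2\sum_{x,\xi}|g|^2.\tag{5.1}$$

### 5.2. The three charts

Fix $\alpha\in\{0,\pi\}^2$, and let $A=K^*K$ on $\ell^2_\alpha$. Put $\beta_n=\alpha-n\bar\theta$. Multiplication by $U_\pm=e^{\pm i\vartheta/h}$ is unitary from $\ell^2_{\pm\beta_n}$ to $\ell^2_\alpha$. Put also $U_0=1$.

For $\bullet\in\{0,+,-\}$, let $K_\bullet=U_\bullet^*KU_\bullet$ and $A_\bullet=K_\bullet^*K_\bullet$. Explicitly,
$$K_\pm=\sum_k\varsigma_k\,e^{[\lambda_k\pm ik\cdot\theta]_k}\,T^k.\tag{5.2}$$
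At $h=0$, the symbols of $K_\bullet$ are $p_0=p$ and $p_\pm(x,\xi)=p(x,\xi\pm\theta(x))$.

Each $A_\bullet$ is a finite sum $\sum_kb_k(x;h)T^k$ with coefficients smooth in $(x,h)$. Hence $A_\bullet\operatorname{Op}(g)$ has the exact symbol
$$\sum_kb_k(x;h)e^{ik\cdot\xi}g(x+hk,\xi).\tag{5.3}$$
Let $L^\bullet_0g+hL^\bullet_1g+h^2L^\bullet_2g+\cdots$ be its Taylor series in $h$. Then $L_0^\bullet=|p_\bullet|^2$, and $L^\bullet_j$ is a differential operator in $x$ alone. Its coefficients are multiples of the derivatives of order $j$ in $(\xi,h)$, at $h=0$, of $b=\sum_kb_ke^{ik\cdot\xi}$.

**Lemma 5.1.** *The coefficients of $L_1^\pm$ vanish at $\xi=0$.*

*Proof.* Write $K_\pm=\sum_k c_k(x;h)T^k$ and $q(x,\xi;h)=\sum_kc_k(x;h)e^{ik\cdot\xi}$. Since $q(x,0;0)=0$ for every $x$, both $q$ and $\nabla_xq$ are $O(|\xi|+|h|)$. Therefore
$$b=\sum_l\overline{c_l(x-hl;h)}\,e^{-il\cdot\xi}\,q(x-hl,\xi;h)=|q(x,\xi;h)|^2+O\big(|h|(|\xi|+|h|)\big).$$
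So $b$ vanishes to second order at $(\xi,h)=(0,0)$. ∎

### 5.3. A partition of unity

Choose $\varepsilon>0$ so small that the $2\varepsilon$-neighborhoods of $\pm\theta(x)$ are disjoint for each $x$, and $|p_\pm|\asymp|\xi|$ for $|\xi|\le2\varepsilon$. This is possible by Lemma 4.1. Let $\chi(\xi)$ be smooth, equal to $1$ for $|\xi|\le\varepsilon$, and supported in $|\xi|\le2\varepsilon$. Put $\Pi_\pm=U_\pm\operatorname{Op}(\chi)U_\pm^*$.

**Lemma 5.2.** *We have*
$$1-\Pi_+-\Pi_-=\operatorname{Op}\big(\chi^0_0+h\chi^0_1+h^2\chi^0_2+O(h^3)\big).$$
*The $\chi_j^0$ are smooth and vanish within distance $\varepsilon$ of $\pm\theta(x)$. Moreover $\chi_0^0=1-\chi(\xi-\theta)-\chi(\xi+\theta)$, and $\chi_1^0,\chi_2^0$ have mean zero in $\xi$.*

*Proof.* In terms of the Fourier coefficients of $\chi$, the symbol of $\Pi_\pm$ is $\sum_{k\in\mathbb Z^2}\hat\chi_k\,e^{ik\cdot\xi\mp i[k\cdot\theta]_k}$. By Taylor's formula,
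$$e^{\mp i[k\cdot\theta]_k}=e^{\mp ik\cdot\theta(x)}\big(1+hq_1(x,k)+h^2q_2(x,k)\big)+O\big(|h|^3(1+|k|)^6\big),$$
where the $q_j$ are polynomials in $k$ without constant term. On summing against the rapidly decaying $\hat\chi_k$, powers of $k$ become derivatives of $\chi$, evaluated at $\xi\mp\theta(x)$. ∎

### 5.4. Local parametrices

Set $(\chi_0^\pm,\chi_1^\pm,\chi_2^\pm)=(\chi,0,0)$. For $t>0$ and $j=0,1,2$, define
$$g_j^\bullet=\frac1{|p_\bullet|^2+t}\Big(\chi_j^\bullet-\sum_{i=1}^jL_i^\bullet g^\bullet_{j-i}\Big),\qquad g^\bullet=g_0^\bullet+hg_1^\bullet+h^2g_2^\bullet.\tag{5.4}$$

**Lemma 5.3.** *For $t\ge h^2$,*
$$(A_\bullet+t)\operatorname{Op}(g^\bullet)=\operatorname{Op}(\chi_0^\bullet+h\chi_1^\bullet+h^2\chi_2^\bullet+r^\bullet).$$
*If $\bullet=\pm$ and $t\le1$, then $g_j^\pm$ and $r^\pm$ are supported in $|\xi|\le2\varepsilon$, and with $w=|\xi|+\sqrt t$,*
$$|\partial_x^\gamma\partial_\xi^\delta g_j^\pm|\le C_{\gamma\delta}\,w^{-2-j-|\delta|},\qquad |r^\pm|\le C|h|^3w^{-3}.\tag{5.5}$$
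*In the remaining cases, all derivatives of $g_j^\bullet$ are $O(1/(1+t))$, and $r^\bullet=O(|h|^3)$.*

*Proof.* The recursion (5.4) cancels the orders $h^0,h^1,h^2$ in (5.3). In the remaining cases $|p_\bullet|^2+t\asymp1+t$ on the relevant supports, and the bounds are immediate.

Let $\bullet=\pm$ and $t\le1$. Then $|p_\pm|^2+t\asymp w^2$. Because $p_\pm(x,0)=0$ for every $x$, we have $|\partial_x^\gamma\partial_\xi^\delta|p_\pm|^2|\le Cw^{2-|\delta|}$. So derivatives in $x$ cost nothing, and each derivative in $\xi$ costs $w^{-1}$. By Lemma 5.1, the coefficients of $L_1^\pm$ obey the same bounds with $w^{1-|\delta|}$. Those of $L_2^\pm$ are smooth. The first bound in (5.5) follows from (5.4) by induction.

For the remainder, expand (5.3) to order two for $g_0$, and to order one for $g_1$ and $g_2$. This gives
$$r^\pm=O(|h|^3w^{-2})+O(|h|^3w^{-3})+h^3L_1^\pm g_2^\pm+O(h^4w^{-4}).$$
Since $L_1^\pm g_2^\pm=O(w^{-3})$ and $|h|\le w$, the second bound follows. ∎

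## 6. Global Resolvent Approximation

Define the global parametrix and the coefficients
$$G=\sum_\bullet U_\bullet\operatorname{Op}(g^\bullet)U_\bullet^*,\qquad I_j(t)=\sum_\bullet\langle g_j^\bullet\rangle .$$
The $I_j$ do not depend on the twist. By Lemma 5.2, $I_0(t)=\langle(|p|^2+t)^{-1}\rangle$. Write $t_*=\min(t,1)$.

**Proposition 6.1.** *There is $M_0$ such that, for large $n$ and $t\ge M_0^2h^2$,*
$$(A+t)^{-1}=G(1+\mathcal E)^{-1},\qquad\|\mathcal E\|\le\tfrac12,\qquad\|(A+t)^{-1}\|_2\le Cn\,t_*^{1/2}/t,\tag{6.1}$$
*and*
$$\big|\operatorname{tr}(A+t)^{-1}-n^2I_0(t)-I_2(t)\big|\le Ch\,t_*^{-1/2}/t.\tag{6.2}$$

**Lemma 6.2.** *We have $I_2(t)=O(t^{-2})$ for $t\geq1$. There is a constant $\mathfrak c=\mathfrak c(\lambda)$ such that $I_2(t)=\mathfrak c/t+O(t^{-1/2})$ for $t\le1$.*

*Proof of Proposition 6.1.* Define $\mathcal E$ by $(A+t)G=1+\mathcal E$. By Lemmas 5.2 and 5.3, $\mathcal E$ is the sum of the operators $U_\bullet\operatorname{Op}(r^\bullet)U_\bullet^*$ and an operator with symbol $O(h^3)$.

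For $a>2$ and $h^2\le t\le1$, we have $\sum_\xi w^{-a}\le Cn^2t^{1-a/2}$. Hence (5.1) and Lemma 5.3 give
$$\|\mathcal E\|_2\le Ch^2/t_*,\qquad\|G\|_2\le Cn\,t_*^{1/2}/t .$$
For large $M_0$, the Neumann series for $(1+\mathcal E)^{-1}$ converges, and (6.1) follows. Since $G-(A+t)^{-1}=(A+t)^{-1}\mathcal E$, the Cauchy–Schwarz inequality gives
$$|\operatorname{tr}G-\operatorname{tr}(A+t)^{-1}|\le Ch\,t_*^{-1/2}/t.$$

Next we replace the sums in (5.1) by integrals. By Poisson summation in the four variables $(x,\xi)$,
$$|\operatorname{tr}\operatorname{Op}(g)-n^2\langle g\rangle|\le Cn^2h^5\max_{|\gamma|+|\delta|=5}\|\partial_x^\gamma\partial_\xi^\delta g\|_{L^1}.$$
For $g=h^jg_j^\pm$ and $t\le1$, this is at most $Cn^2(h/\sqrt t)^{5+j}\le Cht^{-3/2}$. In the other cases it is $O(h^3/(1+t))$. Therefore
$$\operatorname{tr}(A+t)^{-1}=h^{-2}I_0+h^{-1}I_1+I_2+O\big(|h|\,t_*^{-1/2}/t\big).\tag{6.3}$$

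It remains to show that $I_1=0$. Fix $\lambda$ and $t$. The construction did not use the sign of $h$, so (6.3) also holds for $h=-1/n$, with the same $I_j$. By the definition of $[\lambda_k]_k$, changing the sign of $h$ replaces $K$ by $K^*$. The matrices $K^*K$ and $KK^*$ have the same spectrum. Subtracting the two expansions and letting $n\to\infty$ gives $I_1(t)=0$. ∎

*Proof of Lemma 6.2.* For $t\ge1$, we have $g_2^\bullet=\chi_2^\bullet/t+O(t^{-2})$, and $\chi_2^\bullet$ has mean zero.

For $t\le1$, the chart $\bullet=0$ contributes $O(1)$. By (5.4) and Lemma 5.1, $g_2^\pm$ is a finite sum of terms
$$\chi(\xi)\,q(x,\xi)\,(|p_\pm|^2+t)^{-j},\qquad j\ge2,$$
with $q$ smooth and $q=O(|\xi|^{2j-4})$.

In each term, replace $q$ by its Taylor component of degree $2j-4$ and $|p_\pm|^2$ by $|V\cdot\xi|^2$. Then drop $\chi$ and integrate over $\xi\in\mathbb R^2$. These changes alter the integral by $O(\int w^{-3}d\xi)=O(t^{-1/2})$. By scaling, the new integral is a multiple of $1/t$. ∎

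# Part III. Determinants and the Gaussian Free Field

## 7. The Dirac Operator

For the limiting weights $\lambda$, define
$$\mathcal D=V\cdot\nabla+\tfrac12\operatorname{div}V,\qquad \mathcal B_\beta=\mathcal D^*\mathcal D\ \text{ on }L^2_\beta,\qquad a_0=\frac1{4\pi}\int_{\mathbb T}\frac{dx}{\operatorname{Im}(V_1\overline{V_2})}.$$

### 7.1. Small eigenvalues

**Proposition 7.1.** *Let $\Lambda_1^{(n)}\le\Lambda_2^{(n)}\le\cdots$ be the eigenvalues of $n^2A$. There are $c>0$ and $j_0$ such that $\Lambda_j^{(n)}\ge cj$ for $j\ge j_0$. If $\beta_n\to\beta$ modulo $2\pi\mathbb Z^2$ along a subsequence, then $\Lambda_j^{(n)}$ converges along it to the $j$th eigenvalue of $\mathcal B_\beta\oplus\overline{\mathcal B_\beta}$.*

*Proof.* By (6.1), $\operatorname{tr}(n^2A+M^2)^{-2}\le CM^{-2}$ for $M_0\le M\le n$. So at most $CM^2$ eigenvalues lie below $M^2$. For $M>n$ this count is trivial. This proves the first claim.

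Choose representatives with $\beta_n\to\beta$. Write $\mathcal B^+=\mathcal B_\beta$, and let $\mathcal B^-$ be its complex conjugate, acting on $L^2_{-\beta}$. We transfer a function of twist $\pm\beta$ to twist $\pm\beta_n$ by multiplying it by $e^{\pm i(\beta_n-\beta)\cdot x}$, and we omit this factor from the notation.

*Step 1: Consistency.* Let $c_k=\varsigma_ke^{\lambda_k+ik\cdot\theta}$. Then $\sum_kc_k=0$ and $\sum_kkc_k=V$. The coefficients of $K_+$ in (5.2) are $c_k+\frac h2k\cdot\nabla c_k+O(h^2)$. Hence $nK_+\to\mathcal D$ and $nK_+^*\to\mathcal D^*$ on sequences converging in $C^\infty$. It follows that $n^2A_\pm\phi\to\mathcal B^\pm\phi$ uniformly for smooth $\phi$.

*Step 2: Orthogonality.* If $F_\pm^n$ are continuous, have twists $\pm\beta_n$ and converge locally uniformly, then
$$(U_+F_+^n,\,U_-F_-^n)\to0.\tag{7.1}$$
By approximation we may assume that they are bounded in $C^1$. A lattice step in the first coordinate multiplies $e^{2i\vartheta/h}$ by $e^{2i\theta_1(x)}+O(h)$. This factor is bounded away from $1$, so summation by parts bounds the inner product by $O(h)$.

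*Step 3: Upper bound.* Use the test vectors $U_\pm\phi$, with $\phi$ an eigenfunction of $\mathcal B^\pm$. By Steps 1 and 2 and the min–max principle, $\limsup\Lambda_j^{(n)}$ is at most the $j$th eigenvalue of $\mathcal B^+\oplus\mathcal B^-$.

*Step 4: Lower bound.* Let $f_n$ be unit eigenvectors of $n^2A$ whose eigenvalues converge to $\Lambda$. By (6.1) with $t=M_0^2h^2$, we have $f_n=h^2Gu_n$ with $u_n$ bounded. The chart $\bullet=0$ contributes $O(h)$ in norm. The other two charts contribute $U_\pm F_\pm^n$, where
$$F_\pm^n(x)=\sum_\zeta\hat u_\pm(\zeta)\,h^2g^\pm(x,h\zeta)\,e^{i\zeta\cdot x},\qquad\sum_\zeta|\hat u_\pm(\zeta)|^2\le C .$$
Here $\zeta\in\pm\beta_n+2\pi\mathbb Z^2$ and $|h\zeta|\le2\varepsilon$.

By (5.5), $h^2g^\pm(x,h\zeta)$ and its $x$-derivatives are $O((1+|\zeta|)^{-2})$. Since $\sum_\zeta(1+|\zeta|)^{-3}<\infty$, the functions $F^n_\pm$ are bounded in $C^{1/2}$. Pass to a subsequence along which they converge locally uniformly to $F_\pm$.

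Test the eigenvalue equation against $U_\pm\phi$. Steps 1 and 2 give $\mathcal B^\pm F_\pm=\Lambda F_\pm$ weakly, and hence strongly. By (7.1), inner products are preserved in the limit. The first $j$ eigenvectors of $n^2A$ therefore yield $j$ orthonormal eigenvectors of $\mathcal B^+\oplus\mathcal B^-$, which gives the matching lower bound. ∎

### 7.2. The regularized determinant

With $b=\beta/2\pi$, set
$$\Gamma_\tau(\beta)=\frac1{|\eta(\tau)|^{2}}\Big|\sum_{j\in\mathbb Z+1/2}e^{i\pi\tau(j+b_1)^2+2\pi ij(b_2+1/2)}\Big|^2.$$
This function is continuous and $2\pi\mathbb Z^2$-periodic, and it vanishes exactly on $2\pi\mathbb Z^2$.

**Lemma 7.2.** *As $u\to0$, $\operatorname{tr}e^{-u\mathcal B_\beta}=a_0/u+O(u)$. There is $\alpha_0\in\{0,\pi\}^2$, depending only on $\lambda$, such that $\mathcal B_\beta$ is invertible exactly when $\beta+\alpha_0\notin2\pi\mathbb Z^2$. In that case,*
$$\log\operatorname{Det}\mathcal B_\beta:=-\int_0^\infty\Big(\operatorname{tr}e^{-u\mathcal B_\beta}-\frac{a_0}u\Big)\frac{du}u=\mathcal W+\log\Gamma_\tau(\beta+\alpha_0).$$

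**Lemma 7.3.** *We have $\frac12\sum_{\alpha\in\{0,\pi\}^2}\Gamma_\tau(\alpha-\beta)=\Xi_\tau(J\beta/\pi)$.*

*Proof of Lemma 7.2.* The operator $\mathcal D$ is the Lie derivative along $V$ acting on half-densities. By (2.2), it is unitarily equivalent to $v^{1/2}\mathcal D_0v^{1/2}$, where $\mathcal D_0=\tau\partial_1+\partial_2$. The phase of $v^{1/2}$ has some twist $\alpha_0\in\{0,\pi\}^2$. Removing this phase shows that $\mathcal B_\beta$ is unitarily equivalent to $\mathcal D_1^*\mathcal D_1$ on $L^2_{\beta+\alpha_0}$, where
$$\mathcal D_r=e^{r\sigma}\mathcal D_0e^{r\sigma},\qquad\sigma=\tfrac12\log|v|.$$
All $\mathcal D_r$ have index zero. They are invertible exactly when $\mathcal D_0$ is, that is, when $\beta+\alpha_0\notin2\pi\mathbb Z^2$.

Give the torus the flat metric in which $\operatorname{Re}\mathcal D_0$ and $\operatorname{Im}\mathcal D_0$ are orthonormal, with Laplacian $\Delta$ and area form $d\mathrm{vol}$. The matrix
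$$\mathbb D_r=\begin{pmatrix}0&\mathcal D_r^*\\ \mathcal D_r&0\end{pmatrix}$$
is unitarily equivalent, by a multiplication operator, to the Dirac operator of $e^{-4r\sigma}$ times this metric, twisted by a flat unitary line bundle. The Lichnerowicz formula and the heat kernel expansion [Gi, Theorem 4.1.6] give, for smooth $f$ and uniformly in $r\in[0,1]$,
$$\operatorname{tr}(fe^{-u\mathbb D_r^2})=\int f\Big(\frac{e^{-4r\sigma}}{2\pi u}-\frac{r\Delta\sigma}{6\pi}\Big)d\mathrm{vol}+O(u).\tag{7.2}$$
The second term is $-1/(24\pi)$ times the scalar curvature density. Taking $f=1$ and $r=1$ proves the first claim.

Since $\partial_r\mathcal D_r=\sigma\mathcal D_r+\mathcal D_r\sigma$, cyclicity of the trace gives
$$\partial_r\operatorname{tr}e^{-u\mathcal D_r^*\mathcal D_r}=2u\,\partial_u\operatorname{tr}(\sigma e^{-u\mathbb D_r^2}).$$
Divide by $u$, integrate over $u\ge u_0$ and $r\in[0,1]$, and compare the constant terms as $u_0\to0$. By (7.2),
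$$\log\operatorname{Det}\mathcal D_1^*\mathcal D_1-\log\operatorname{Det}\mathcal D_0^*\mathcal D_0=2\int_0^1\frac{r\|d\sigma\|^2}{6\pi}\,dr=\mathcal W .$$

Finally, $\operatorname{Det}$ is the zeta-regularized determinant. For the flat operator $\mathcal D_0^*\mathcal D_0$ with twist $\beta\notin2\pi\mathbb Z^2$, it equals $\Gamma_\tau(\beta)$. This is Kronecker's second limit formula, in the form of [RS, Theorem 4.1]. ∎

*Proof of Lemma 7.3.* Write $\tau=\tau_1+i\tau_2$ and $b=-\beta/2\pi$. Expand the squared modulus as a double sum over $j,j'$.

Summing over $\alpha_2$ gives a factor $2$ and forces $j-j'=2l$ with $l\in\mathbb Z$. After summing over $\alpha_1$, the variable $y=(j+j')/2+b_1+\alpha_1/2\pi$ runs through $b_1+\frac12\mathbb Z$. Hence
$$\frac{|\eta(\tau)|^2}2\sum_\alpha\Gamma_\tau(\alpha-\beta)=\sum_{y,l}e^{-2\pi\tau_2(y^2+l^2)+4\pi il(\tau_1y+b_2)}.$$
Poisson summation in $l$ turns the right side into
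$$\frac1{\sqrt{2\tau_2}}\sum_{q\in\mathbb Z^2}\exp\Big(-\frac{\pi}{2\tau_2}\big|\tau(q_1+2b_1)+q_2+2b_2\big|^2\Big).$$
Substitute $m=Jq$. ∎

## 8. Asymptotics of the Kasteleyn Determinant

**Proposition 8.1.** *For every liquid weight function, the constant $\mathfrak c$ of Lemma 6.2 is zero. Put $\mathcal L=-\frac12\int_0^\infty I_2(t)\,dt$. Under Assumption 2.3, for each $\alpha\in\{0,\pi\}^2$,*
$$e^{-n^2\mathcal F_n}|D_\alpha|=e^{\mathcal W+\mathcal L}\,\Gamma_\tau(\alpha+\alpha_0-n\bar\theta_n)+o(1).$$

*Proof.* It suffices to work along a subsequence on which $\beta_n\to\beta$ modulo $2\pi\mathbb Z^2$. Define
$$\varphi(y)=\log(1+1/y)-\frac1{1+y}.$$
This function is positive and decreasing, with $\varphi(y)\le y^{-2}$ and $\int_0^\infty\varphi=1$. For $y,t>0$,
$$\log y=\log(y+t)-\frac t{y+t}-\varphi(y/t).\tag{8.1}$$

*Step 1: Splitting the determinant.* Fix $M\ge M_0$ and set $t=M^2h^2$. Let $\Theta(u)=\operatorname{tr}(A+u)^{-1}-n^2I_0(u)$. Then
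$$\log\det(A+t)-n^2\langle\log(|p|^2+t)\rangle=-\int_t^\infty\Theta(u)\,du.$$
On $[t,n^3]$ we estimate $\Theta-I_2$ by (6.2). For $u\ge n^3$, both $\Theta$ and $I_2$ are $O(n^2u^{-2})$, because $A$ is bounded.

Apply (8.1) to the eigenvalues of $A$ and to $|p|^2$, and subtract. We obtain
$$\log\det A-2n^2\mathcal F_n=n^2\langle\varphi(|p|^2/t)\rangle-\operatorname{tr}\varphi(A/t)+\Upsilon(t)+O(M^{-1}+h\log n),\tag{8.2}$$
where $\Upsilon(t)=-\int_t^\infty I_2(u)\,du-tI_2(t)$. By Lemma 6.2, $\Upsilon(t)=\mathfrak c\log t+\mathfrak c'+O(t^{1/2})$ for a constant $\mathfrak c'$.

*Step 2: The continuum part.* Substitute $\xi=\pm\theta(x)+h\zeta$ near the two zeros of $p$. Dominated convergence gives
$$n^2\langle\varphi(|p|^2/t)\rangle\to2\int_{\mathbb T}\int_{\mathbb R^2}\varphi\Big(\frac{|V\cdot\zeta|^2}{M^2}\Big)\frac{d\zeta\,dx}{(2\pi)^2}=2a_0M^2.$$

Suppose that $\mathcal B_\beta$ is invertible. By Proposition 7.1 and dominated convergence, $\operatorname{tr}\varphi(A/t)\to2\operatorname{tr}\varphi(\mathcal B_\beta/M^2)$. Put $\Omega(y)=1-e^{-y}-ye^{-y}$. Frullani's formula gives
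$$\operatorname{tr}\varphi(\mathcal B_\beta/M^2)=\int_0^\infty\Omega(uM^2)\operatorname{tr}e^{-u\mathcal B_\beta}\,\frac{du}u .$$
The function $\Omega$ increases from $0$ to $1$, and $\int_0^\infty\Omega(y)y^{-2}dy=1$. By Lemma 7.2, the right side is $a_0M^2-\log\operatorname{Det}\mathcal B_\beta+o(1)$ as $M\to\infty$.

The terms $2a_0M^2$ cancel in (8.2). Thus
$$\limsup_{n}\big|\log\det A-2n^2\mathcal F_n-\Upsilon(M^2h^2)-2\log\operatorname{Det}\mathcal B_\beta\big|\le\epsilon(M),\tag{8.3}$$
where $\epsilon(M)\to0$ as $M\to\infty$.

*Step 3: Absence of a logarithmic term.* Take a constant sequence of weights. By Lemma 7.2, we can choose $\alpha$ and a subsequence for which $\mathcal B_\beta$ is invertible. Comparing (8.3) at $M$ and at $2M$ gives $|\mathfrak c|\log4\le\epsilon(M)+\epsilon(2M)$. Hence $\mathfrak c=0$ for every liquid weight function.

*Step 4: Conclusion.* Return to a general sequence. Now $|I_2(u)|\le C\min(u^{-1/2},u^{-2})$ uniformly in $n$, and $I_2(u)$ is continuous in the weights. So $\Upsilon(M^2h^2)\to2\mathcal L(\lambda)$.

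If $\mathcal B_\beta$ is invertible, the claim follows from (8.3), Lemma 7.2 and $\det A=|D_\alpha|^2$.

If it is not, then $\Lambda_1^{(n)}\to0$, so $\operatorname{tr}\varphi(A/t)\to\infty$. The other terms on the right of (8.2) remain bounded. Hence $e^{-n^2\mathcal F_n}|D_\alpha|\to0$, which is the claim in this case. ∎

Let $I_2(x,t)$ be the average of $\sum_\bullet g_2^\bullet(x,\xi)$ over $\xi$. The proof of Lemma 6.2 applies for each $x$ and gives a coefficient $\mathfrak c(x)$, whose integral is $\mathfrak c=0$. Therefore
$$\mathcal L=-\frac12\int_{\mathbb T}\int_0^\infty\Big(I_2(x,t)-\frac{\mathfrak c(x)}t\mathbf 1_{t<1}\Big)dt\,dx.\tag{8.4}$$
By (5.4), the inner integral depends only on the weights and their first two derivatives at $x$. It vanishes for constant weights.

## 9. Convergence to the Gaussian Free Field

We first determine the signs of the four determinants, and then prove the two theorems.

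*Proof of Theorem 2.4.* Pass to a subsequence along which $\alpha_0-n\bar\theta_n\to\beta_*$ modulo $2\pi\mathbb Z^2$. For a constant form $s\in\mathbb R^2$, let $E_\alpha(s)$ correspond to the weights $\lambda^{(n)}+hs$. By (4.2), this change moves $n\bar\theta_n$ by $J^{-1}\mathsf gs+o(1)$. Proposition 8.1 gives
$$e^{-n^2\mathcal F(\lambda^{(n)}+hs)}\,|E_\alpha(s)|\to\gamma_\alpha(s):=e^{\mathcal W+\mathcal L}\,\Gamma_\tau(\alpha+\beta_*-J^{-1}\mathsf gs).$$
The convergence is locally uniform in $s$, because Proposition 8.1 applies to every convergent sequence $s_n$. The zero sets of the four functions $\gamma_\alpha$ are nonempty, discrete and pairwise disjoint.

Suppose that $\gamma_\alpha(0)>0$. Choose $\alpha'\ne\alpha$ and a zero $s'$ of $\gamma_{\alpha'}$. Join $0$ to $s'$ by a path that avoids the zeros of $\gamma_\alpha$. For large $n$, the real continuous function $E_\alpha(s)$ has constant sign along this path, and $|E_\alpha(s')|>|E_{\alpha'}(s')|$. Since $E_\alpha(s')+E_{\alpha'}(s')\ge0$, that sign is positive.

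If instead $\gamma_\alpha(0)=0$, then $E_\alpha(0)=o(e^{n^2\mathcal F_n})$. In both cases, Propositions 3.1 and 8.1 give
$$e^{-n^2\mathcal F_n}Z_n=\frac{e^{\mathcal W+\mathcal L}}2\sum_\alpha\Gamma_\tau(\alpha+\alpha_0-n\bar\theta_n)+o(1).$$

The shift by $\alpha_0$ only permutes the four terms. By Lemma 7.3 and $J\bar\theta_n=\pi\bar\rho_n$, the right side equals $e^{\mathcal W+\mathcal L}\,\Xi_\tau(n\bar\rho_n)+o(1)$. The function $\Xi_\tau$ is bounded below by a positive constant, so the error is also a relative error $o(1)$. Every subsequence has a further subsequence of this kind, which proves the theorem. ∎

*Proof of Theorem 2.5.* By (2.1),
$$\mathbb E\,e^{X_n(\omega)}=\frac{Z_n(\lambda^{(n)}+h\omega)}{Z_n(\lambda^{(n)})}.$$
Both sequences of weights converge to $\lambda$. Theorem 2.4 therefore applies to both, with the same $\mathcal W$, $\mathcal L$ and $\tau$. By Proposition 4.2 and Taylor's formula,
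$$n^2\big(\mathcal F(\lambda^{(n)}+h\omega)-\mathcal F_n\big)=n\int\rho_n\cdot\omega\,dx+\frac{s\cdot\mathsf gs+\|\omega^{\rm co}\|^2}{2\pi}+o(1),$$
and
$$n\bar\rho(\lambda^{(n)}+h\omega)=n\bar\rho_n+\frac{\mathsf gs}\pi+o(1).$$
The function $\Xi_\tau$ is positive, continuous and periodic. Hence
$$\mathbb E\exp\Big(X_n(\omega)-n\int\rho_n\cdot\omega\,dx\Big)=e^{\|\omega^{\rm co}\|^2/(2\pi)}\,e^{s\cdot\mathsf gs/(2\pi)}\,\frac{\Xi_\tau(n\bar\rho_n+\mathsf gs/\pi)}{\Xi_\tau(n\bar\rho_n)}+o(1).$$
Apply the identity
$$\frac{s\cdot\mathsf gs}{2\pi}-Q\Big(y-\frac{\mathsf gs}\pi\Big)=s\cdot y-Q(y)$$
with $y=m-n\bar\rho_n$ to each term of the numerator. This gives the stated formula. ∎
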